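\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\partial\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{On CR manifolds whose Levi form has two positive eigenvalues, or none}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the filling problem by complex collars for abstract CR manifolds,
in terms of the number of positive eigenvalues of the Levi form. Two
positive eigenvalues suffice, whatever the others may be; Catlin's theorem
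required three. With no positive eigenvalue, a filling exists locally,
without any assumption of nondegeneracy or finite type. Filling can fail
when there is exactly one positive eigenvalue, and also at points where
their number jumps from zero to two.
\end{abstract}

The filling problem asks whether a given CR manifold bounds a complex
manifold. We study it for arbitrary smooth CR structures, which need be
neither embeddable nor close to a known boundary. We ask for a collar.
Whether the collar closes up to a compact manifold is a different question,
which is not treated here.

Let $X$ be a smooth CR manifold of hypersurface type and dimension
$2n-1\geq3$. Fix a real 1-form $\eta$ whose kernel is the maximal complex
distribution, and a vector field $T$ with $\eta(T)=1$. The Levi form is
$\cL(V)=i\eta([V,\overline V])$ for $V\in T^{1,0}X$. An open set
$X'\subset X$ is \emph{fillable} if some neighbourhood of $X'\times\{0\}$ in
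$X'\times[0,\infty)$ carries an integrable almost complex structure $J$,
smooth up to the boundary, which induces the CR structure and for which $JT$
points inward. Thus the ball fills a sphere with positive Levi form.
Replacing $\eta$ by $-\eta$ amounts to filling the \emph{other side}.

For small deformations, the basic result is the following \cite{Kir79}.

\begin{thm*}[Kiremidjian]
Let $N$ be a compact complex manifold with Levi nondegenerate boundary and
$H^2_c(N,T^{1,0})=0$. If the number of positive Levi eigenvalues is not $1$,
every small CR deformation of $\partial N$ bounds a deformation of $N$.
\end{thm*}

Biquard \cite{Biq02} showed that the excluded case is a true exception: for
the quadrics of $P^n$ with one positive eigenvalue, there is an infinite
dimensional space of obstructions. For general CR structures one has a
theorem with stronger hypotheses on the Levi form \cite{Cat94}.

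\begin{thm*}[Catlin]
If the Levi form has at least three positive eigenvalues everywhere, or is
negative definite everywhere, then smoothly bounded relatively compact
domains of $X$ are fillable.
\end{thm*}

Certain degenerate semidefinite Levi forms were later treated under finite
type assumptions \cite{CatCho06,Cho02}. Two cases remained: two positive
eigenvalues, and general Levi forms with no positive eigenvalue. We settle
both.

\begin{thm}\label{th-two}
If the Levi form has at least two positive eigenvalues at every point, then
every relatively compact open subset of $X$ is fillable. In particular $X$
is fillable if it is compact.
\end{thm}

Nothing is assumed about the other eigenvalues, and $X$ need not be locally
embeddable. For example, the theorem fills every compact CR manifold of
dimension $7$ and signature $(2,1)$.

\begin{thm}\label{th-zero}
If the Levi form has no positive eigenvalue at any point, then every point
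has a fillable neighbourhood. If moreover $X$ is compact and carries a smooth
real function $q$ whose complex Hessian is positive definite on $\ker\cL$ at
each point, then $X$ is fillable.
\end{thm}

The Hessian on $\ker\cL$ is $V\overline Vq-[V,\overline V]^{0,1}q$, which
makes sense because $\eta([V,\overline V])=0$ at the point considered. The
hypotheses on the Levi form cannot be relaxed to allow one positive
eigenvalue, nor merged into the single condition that this never occurs.

\begin{thm}\label{th-one}
In each of the following classes there is a CR manifold with a point which
has no fillable neighbourhood:
\begin{enumerate}
\item the Levi form has everywhere one positive, $r$ negative and $n-2-r$
zero eigenvalues, for any given $0\leq r\leq n-2$;
\item $n=3$, and at each point the Levi form is positive definite or zero.
\end{enumerate}
For $r=1$ one can arrange that neither side is fillable near this point.
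\end{thm}

\begin{cor}
A Levi nondegenerate CR manifold of signature other than $(1,1)$ is fillable
on one of its sides near every point, and globally if it is compact. In
signature $(1,1)$ this fails, even locally.
\end{cor}

Following Catlin, we start from a formal filling and work in a thin region
which narrows to a cusp along its edge (section \ref{sec-1}). This region is
bounded by $X$ and by an inner hypersurface. With only two positive
eigenvalues, the $\db$-Neumann estimate for $(0,2)$-forms fails on that
hypersurface, so we impose no boundary condition there. We use only an
interior estimate of Andreotti--Vesentini type \cite{AndVes65}, with a weight
of strength $N$ (section \ref{sec-2}). After one correction of the structure,
the remaining Nijenhuis tensor is nearly harmonic. Agmon's method
\cite{Agm82} then shows that it is small for a stronger weight. We can
therefore raise $N$ by a power of $N$ less than $\frac12$, while moving the
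inner hypersurface by little more than $1/N$. These displacements have a
finite sum (section \ref{sec-3}). No derivatives are lost, and the
Nash--Moser theorem is not needed. The examples (section \ref{sec-4}) adapt
those of Nirenberg \cite{Nir74} and Jacobowitz--Treves \cite{JacTre83}.

\section{The formal filling}\label{sec-1}

We call case (I) the situation of theorem \ref{th-two}, and case (II) that of
theorem \ref{th-zero}. Let $\Omega=X\times[0,1)$, with second coordinate
$\rho$, and put $\ell=-\log\rho$. Everything takes place near a compact
subset of $X\times\{0\}$. We fix a metric $g_0$, smooth up to the boundary,
with connection $\nabla$. A tensor is \emph{flat} if it vanishes to infinite
order at $\rho=0$.

\subsubsection*{Integrability}

For an almost complex structure $J$, put $E^p=\Lambda^{0,p}\otimes T^{1,0}$.
The Nijenhuis tensor $\Phi=\Phi_J\in E^2$ and the operator $P:E^0\to E^1$ are
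given by
\[
\Phi(\overline V,\overline W)=[\overline V,\overline W]^{1,0},\qquad
(PV)(\overline W)=[\overline W,V]^{1,0}.
\]
The Leibniz rule extends $P$ to $E^p\to E^{p+1}$. We regard sections of $E^p$
as tensors on $\Omega$. We write $*$ for any contraction whose coefficients
are smooth functions of the point, of $J$, and of the tensor $\xi$ below.
Then
\begin{equation}\label{bianchi}
P\Phi=0,\qquad P^2u=\Phi*\nabla u+(\nabla\Phi+\Phi+\nabla J*\Phi)*u .
\end{equation}
The first equation is the Jacobi identity. For the second, decompose
$d=\partial+\db+\mu+\overline\mu$ by type, where $\mu$ and $\overline\mu$ are
algebraic and real-linear in $\Phi$. On scalar forms
$\db^2=-\partial\overline\mu-\overline\mu\partial$, and on vector fields the
Jacobi identity gives
\[
(P^2V)(\overline A,\overline B)=[\Phi(\overline A,\overline B),V]^{1,0}
-\Phi(\overline A,[\overline B,V]^{0,1})
+\Phi(\overline B,[\overline A,V]^{0,1}).
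\]

A small $\xi\in E^1$ defines a new structure $J'$, whose $(0,1)$-vectors are
the $\overline V+\xi(\overline V)$. Expanding their brackets gives
\begin{equation}\label{newton}
\Phi_{J'}=\Phi+P\xi+R,\qquad R=\xi*(\Phi+\nabla\xi+\xi+\nabla J*\xi).
\end{equation}

\begin{lem}
Near $X$ there is a smooth almost complex structure $J_0$ which induces the
CR structure, satisfies $J_0T=\partial_\rho$, and has flat Nijenhuis tensor.
\end{lem}

\begin{proof}
Consider vector fields on $X$ with coefficients in $C^\infty(X)[[\rho]]$. The
operator $e^{i\rho\operatorname{ad}T}$ is an automorphism of their Lie
algebra. It carries $T^{0,1}X$ to a formal involutive subbundle, which is
preserved by brackets with $\partial_\rho-iT$. Write this subbundle as a
graph over $T^{0,1}X$ and realize it smoothly by Borel's theorem. Together
with $\partial_\rho-iT$, it spans the $(0,1)$-vectors of $J_0$.
\end{proof}

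In the rest of this section, types refer to $J_0$. We identify $\ddb f$ with
the Hermitian form $V\mapsto\ddb f(V,\overline V)$. On $T^{1,0}X$ we have
$-\ddb\rho=\frac12\cL$.

\subsubsection*{Convexity}

We choose functions $a\leq1$ and $q\geq0$ as follows.
\begin{itemize}
\item In case (I), $q=0$, and $a\in C_c^\infty(X)$ is nonnegative, and
positive on the open set to be filled.
\item In the local part of case (II), $q=|z|^2$, in coordinates centred at
the given point in which $J_0$ is standard at the origin. We take
$a=\varepsilon-q$, with $\varepsilon$ so small that $\ddb q>0$ on
$\{q\leq\varepsilon\}$.
\item In the compact part of case (II), $q$ is the given function plus a
constant, and $a=1$.
\end{itemize}
For a constant $M\geq0$ and a small $\delta>0$, put
\[
b=-\log(\delta a),\qquad \psi=\ell-Mq-b,\qquad
U=\{a>0,\ \rho>0,\ \psi>b\}.
\]
If $\delta$ is small, then on $U$
\begin{equation}\label{size}
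\rho<\delta^2a^2,\qquad 1\leq b<\psi\leq\ell\leq3\psi,\qquad
|\nabla^k\psi|+|\nabla^kb|\leq C_k\rho^{-k}\quad(k\geq1).
\end{equation}
The sets $U\cap\{\psi\leq t\}$ are relatively compact in $\{a>0,\ \rho>0\}$.
All constants from now on are independent of $\delta$, provided $\delta$ is
small.

\begin{lem}\label{lem-metric}
There are $M$ and a Hermitian metric $g$ on $U$, with fundamental form
$\omega$, such that:
\begin{enumerate}
\item $g\geq cg_0$, and $|\nabla^kg|\leq C_k\rho^{-C_k}$ for all $k\geq0$;
\item $d\omega$, $d\psi$, $db$, $\ddb\psi$ and $\ddb b$ are bounded for $g$;
\item for $0\leq K\leq2$, the eigenvalues of $\ddb(\psi-Kb)$ with respect to
$g$ satisfy the following. In case {\rm(I)}, any $n-2$ of them have sum at
least $\frac13$. In case {\rm(II)}, any two have sum at most $-\frac13$.
\end{enumerate}
\end{lem}

\begin{proof}
We use $\ddb\ell=-\rho^{-1}\ddb\rho+|\partial\ell|^2$.

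\emph{Case {\rm(I)}.} Take $M=0$. View $\frac12\cL$ as an endomorphism $A$,
self-adjoint for some metric $h_0$ on $T^{1,0}X$. Near the support of $a$,
its two largest eigenvalues exceed some $\kappa>0$. Choose a smooth function
$\theta>0$ with $\theta(t)=t$ for $t\geq\kappa$ and $\theta(t)\geq2n|t|$ for
$t\leq0$. For the metric $h=h_0(\theta(A)\cdot,\cdot)$, the form $\frac12\cL$
has two eigenvalues equal to $1$, and none below $-1/(2n)$. Extend $h$ to a
smooth semipositive form of rank $n-1$ on $T^{1,0}\Omega$, definite on
$\ker\partial\rho$, and put
\[
g=\rho^{-1}h+|\partial\ell|^2 .
\]
Then $g\geq cg_0/\rho$, so a smooth $p$-form has $g$-norm $O(\rho^{p/2})$.

In a $g$-unitary frame adapted to $\ker\partial\rho\oplus\ker h$, the matrix
of $\ddb\ell$ is block diagonal up to $O(\sqrt\rho)$. Its blocks are the
matrix of $\frac12\cL$ for $h$, and $1$. Three eigenvalues are thus close to
$1$, and any $n-2$ eigenvalues have sum at least $\frac12-O(\sqrt\rho)$. By
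\eqref{size},
\[
|db|_g\leq C\sqrt\rho/a\leq C\delta,\qquad
|\ddb b|_g\leq C\rho/a^2\leq C\delta^2 .
\]
This gives (3). Differentiating
$\omega=\rho^{-1}\omega_h+i\partial\ell\wedge\db\ell$ shows that $d\omega$ is
bounded; the terms caused by the nonintegrability of $J_0$ are $O(\rho^k)$
for all $k$.

\emph{Case {\rm(II)}.} For $V\in T^{1,0}\Omega$, let $V'$ be its projection
on $\ker\partial\rho$, a bundle which we identify smoothly with $T^{1,0}X$.
Put $L(V)=-\frac12\cL(V')\geq0$. For small $\rho$,
\begin{align*}
\ddb\rho(V,\overline V)&\geq L(V)-C\rho|V|^2-C|V|\,|\partial\rho(V)|,\\
\ddb q(V,\overline V)&\geq c|V|^2-CL(V)-C|\partial\rho(V)|^2 .
\end{align*}
The second inequality follows by compactness from the positivity of $\ddb q$
on $\ker\cL$. Taking $M$ large and then $\rho$ small, we get
$\rho^{-1}\ddb\rho+M\ddb q\geq g_0-|\partial\ell|^2$. Also
$\ddb b\geq|\partial b|^2$, by the choice of $a$. Hence
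\[
g:=-\ddb\psi+6|\partial\ell|^2\ \geq\ g_0+4|\partial\ell|^2+\ddb b .
\]
The form $-\ddb\psi=g-6|\partial\ell|^2$ has $n-1$ eigenvalues equal to $1$,
and the last is at least $-\frac12$. Adding $K\ddb b\geq0$ gives (3). The
same inequality bounds $d\ell$, $db$, $\ddb b$ and $\ddb\psi$, hence also
$d\psi$ and $\ddb\ell$. Finally
$d\omega=6i\,d(\partial\ell\wedge\db\ell)+O(\rho^k)$ for all $k$, so
$d\omega$ is bounded.

In both cases (1) is clear from the formula for $g$.
\end{proof}

\section{The basic estimate}\label{sec-2}

\subsubsection*{Weights}

Since $\Phi_{J_0}$ is flat, there is a smooth convex function $\sigma\geq0$
on $[0,\infty)$ with $0\leq\sigma'(t)\leq t$, $\sigma'(t)\to\infty$, bounded
derivatives of each order at least two, and
\begin{equation}\label{sigma}
|\Phi_{J_0}|+|\nabla\Phi_{J_0}|+|\nabla^2\Phi_{J_0}|\leq Ce^{-2\sigma(\ell)}.
\end{equation}
Indeed, let $\sigma'$ be a smoothed staircase with unit steps, placed far
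enough apart. Note that $e^{-\sigma(\psi)}=O(\rho^k)$ on $U$ for all $k$. Our
weights are
\[
\varphi=N(\psi-Kb)+\sigma(\psi),\qquad N\geq1,\quad 0\leq K\leq2 .
\]

Let $J$ be an almost complex structure close to $J_0$ on an open subset of
$U$. We write $E^p$ as a bundle of forms with values in a bundle $F$:
\begin{align*}
E^p&=\Lambda^{0,p}\otimes F,& F&=T^{1,0}&&\text{in case (I)},\\
E^p&=\Lambda^{n,p}\otimes F,& F&=T^{1,0}\otimes\Lambda^nT^{1,0}&&\text{in case (II)}.
\end{align*}
Forms and volumes are measured by the $J$-invariant part of $g$. The bundle
$F$ gets the metric induced by the $J$-invariant part of $g_0$, multiplied by
$e^{2\varphi}$. This defines an $L^2$ norm $\|\cdot\|$ and a formal adjoint
$P^*$. Apart from the weight, the pointwise norms and the volume form agree
with those of $g_0$ up to factors $C\rho^{-C}$.

\subsubsection*{The Bochner--Kodaira inequality}

\begin{lem}\label{lem-basic}
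There are constants $m$, $N_0$ and $c>0$ with the following property. Suppose
that $J-J_0$ and its first two derivatives are bounded by $\rho^m$, and that
$N\geq N_0$. Then every compactly supported section $u$ of $E^2$ satisfies
\[
cN\|u\|^2\leq\|Pu\|^2+\|P^*u\|^2 .
\]
\end{lem}

\begin{proof}
For $m$ large, lemma \ref{lem-metric} remains true for $J$, with $\frac14$ in
place of $\frac13$, and $\Phi_J$ is bounded for $g$. Give $F$ the unitary
connection whose $(0,1)$-part is induced by $P$. Decompose its exterior
derivative by type as $D'+D''+\mu+\overline\mu$, so that $D''=\pm P$. Let
$\Lambda$ be contraction with $\omega$. Then
\[
D''^*=-i[\Lambda,D']+\tau_1,\qquad D'^*=i[\Lambda,D'']+\tau_2,
\]
where $\tau_1,\tau_2$ are algebraic and bounded independently of $\varphi$.
To see this, take Riemannian normal coordinates at a point, and a frame of
$F$ in which the connection form vanishes there. The identities hold with
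$\tau_i=0$ for constant $J$. So the $\tau_i$ are linear in the Levi-Civita
derivative of $J$, which is in turn linear in $d\omega$ and $\Phi_J$
\cite[IX.4.2]{KobNom69}.

As in the integrable case \cite[VII.1]{Dem12}, the Jacobi identity for graded
commutators gives
\[
[D'',D''^*]=[D',D'^*]+\big[i[D',D''],\Lambda\big]+[D'',\tau_1]-[D',\tau_2].
\]
Pair with $u$, integrate the last two terms by parts, and apply the
Cauchy--Schwarz inequality:
\[
2\big(\|Pu\|^2+\|P^*u\|^2\big)\geq
\big\langle\big[i[D',D''],\Lambda\big]u,u\big\rangle-C\|u\|^2 .
\]
Now $[D',D'']$ is the $(1,1)$-part of the curvature of $F$, minus
$[\mu,\overline\mu]$. The curvature of the unweighted metric involves two
derivatives of $J$, so it is bounded for $g_0$, hence for $g$. Thus
$[D',D'']=-2\ddb\varphi+O(1)$. Moreover, at each point,
\[
\ddb\varphi=(N+\sigma')\,\ddb(\psi-K'b)+\sigma''|\partial\psi|^2,\qquad
K'=\frac{NK}{N+\sigma'}\in[0,2],
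\]
and the last term is bounded. Let $\lambda_1,\dots,\lambda_n$ be the
eigenvalues of $\ddb\varphi$. On the component indexed by a pair $I$, the
operator $[-2i\ddb\varphi,\Lambda]$ is multiplication by
$2\sum_{i\notin I}\lambda_i$ in bidegree $(0,2)$, and by
$-2\sum_{i\in I}\lambda_i$ in bidegree $(n,2)$. In both of our cases this is
at least $N/2-C$.
\end{proof}

\section{Filling}\label{sec-3}

We now prove theorems \ref{th-two} and \ref{th-zero} together.

\subsubsection*{The induction}

The steps are indexed by $j\geq j_0$, where $j_0$ is large. Put
\[
N_j=j^{3/2},\qquad t_j=j^{-5/4},\qquad K_{j_0}=1,\qquad K_{j+1}=K_j+t_j,
\]
so that $K_j<2$ for all $j$, and
\[
\psi_j=\psi-K_jb,\qquad \varphi_j=N_j\psi_j+\sigma(\psi),\qquad
U_j=\{\psi_j>0\}\subset U.
\]
We interpolate between $U_j^0=U_j$ and $U_j^5=U_{j+1}$ by the sets
$U_j^i=\{\psi_j>it_jb/5\}$. Two inequalities drive the proof:
\begin{align}
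e^{-\varphi_j}&\leq\rho^{\,j^{1/4}/33}e^{-\sigma(\psi)}&&\text{on }U_j^1,
\label{small}\\
e^{-\varphi_j-j^{2/3}\psi_j}&\leq\rho^{\,j^{1/4}/6}e^{-\varphi_{j+1}}
&&\text{on }U_{j+1}.\label{gain}
\end{align}
For the first, $\ell\leq3(\psi_j+2b)\leq33\psi_j/t_j$ on $U_j^1$. For the
second, $N_{j+1}-N_j\leq\frac12j^{2/3}$ and $\psi_j=\psi_{j+1}+t_jb$, so
\[
\varphi_j+j^{2/3}\psi_j-\varphi_{j+1}\geq\tfrac12j^{2/3}\psi_{j+1}+j^{1/4}b
\geq j^{1/4}\ell/6 .
\]

At step $j$, let $B(x)$ be the $g_0$-ball with centre $x$ and radius
$\rho(x)^2/j^2$. Let $|f|_k(x)$ be the $C^{k,1/2}$ norm of $f$ on $B(x)$, for
the metric $g_0$. By \eqref{size}, on any fixed multiple of $B(x)$ the
functions $\ell$ and $\varphi_j$ have bounded oscillation, and $\psi_j$ and
$b$ have oscillation $O(j^{-2})$. In particular such a ball lies in $U_j^i$
if $x\in U_j^{i+1}$. We write
\[
A\lesssim B\quad\text{if}\quad A\leq C(j/\rho)^CB,
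\]
with $C$ independent of $j$, $x$ and $\delta$. Since $\rho\leq\frac12$, the
powers of $\rho$ in \eqref{small} and \eqref{gain} absorb any such factor
when $j_0$ is large.

Fix $m$ as in lemma \ref{lem-basic}, and so large that a section bounded by
$\rho^me^{-\varphi}$ has norm $\|\cdot\|\leq C$. We construct smooth almost
complex structures $J_j$, defined on all the balls $B(x)$ with $x\in U_j$,
such that on $U_j$
\begin{equation}\label{ind}
|J_j-J_0|_2\leq(1-1/j)\rho^m,\qquad
|\Phi_{J_j}|_1\leq\rho^me^{-\varphi_j}.
\end{equation}
We start with $J_{j_0}=J_0$. Once $j_0$ is fixed, \eqref{ind} holds for
$j=j_0$ if $\delta$ is small enough. This follows from \eqref{sigma}, because
$\varphi_{j_0}\leq N_{j_0}\ell+\sigma(\ell)$ and $\sigma(\ell)/\ell\to\infty$.

Assume \eqref{ind} for some $j$. The objects $\Phi$, $P$, $P^*$ and
$\|\cdot\|$ now refer to $J_j$ and to $\varphi=\varphi_j$.

\subsubsection*{The linear equation}

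On $\bigoplus_pE^p$ consider the operators
\[
D=P+P^*,\qquad \cD=D+i\Pi,
\]
where $\Pi$ is the projection on the degrees other than $2$. Both are
elliptic. Using all the degrees is what prevents a loss of derivatives.

Let $Q$ be either operator. At each point its symbol becomes the standard
one after changes of coordinates and frames whose norms, and those of their
inverses, are $\lesssim1$. Its coefficients involve $J_j$ and, linearly,
$\nabla J_j$. Their $C^{1,1/2}$ norms are $\lesssim1$. Rescaling to balls of
radius $(\rho/j)^C$, the usual interior estimates give
\begin{equation}\label{ell}
\begin{split}
\|\nabla f\|_{L^2(B)}&\lesssim\|Qf\|_{L^2(B)}+\|f\|_{L^2(B)},\\
|f|_{k+1}&\lesssim|Qf|_k+\|f\|_{L^2(B)}\qquad(k=0,1).
\end{split}
\end{equation}
Here the norms are unweighted, and those on the right are taken on the
doubled ball.

\begin{lem}\label{lem-solve}
There is a smooth solution of $\cD w=\Phi$ on $U_j^1$ such that
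$|w|_2\lesssim e^{-\varphi}$ on $U_j^2$.
\end{lem}

\begin{proof}
Let $v$ be smooth with compact support in $U_j^1$, and put
$f=\cD^*v=Dv-i\Pi v$. Since $D$ is symmetric,
\[
\|\Pi v\|^2=|\im\langle f,v\rangle|\leq\|f\|\,\|v\|,\qquad
\|Dv\|\leq\|f\|+\|v\|.
\]
By \eqref{bianchi} and \eqref{ind}, the coefficients of $P^2$ are
$O(e^{-\varphi})$. Sum the first estimate of \eqref{ell} over a covering by
balls with bounded overlap, and use \eqref{small}. For $j_0$ large this gives
$\|P^2v\|\leq\|Dv\|+\|v\|$. Hence
\[
\|Pv\|^2+\|P^*v\|^2=\|Dv\|^2-2\re\langle P^2v,v\rangle
\leq C(\|f\|^2+\|v\|^2).
\]
Applying lemma \ref{lem-basic} to the component of degree $2$, we find
\[
\|v\|^2\leq CN_j^{-1}(\|f\|^2+\|v\|^2)+\|f\|\,\|v\|,
\]
so $\|v\|\leq2\|\cD^*v\|$. The Hahn--Banach theorem gives a solution with
$\|w\|\leq2\|\Phi\|\leq C$. It is smooth by ellipticity, and \eqref{ell}
gives the pointwise bound.
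\end{proof}

The part of degree $2$ of the equation is $Pw_1+P^*w_3=\Phi$. We put
\[
\xi=-w_1,\qquad h=P^*w_3=\Phi+P\xi,
\]
and let $J_{j+1}$ be the deformation of $J_j$ by $\xi$. By \eqref{newton} and
\eqref{bianchi},
\begin{equation}\label{h}
\Phi_{J_{j+1}}=h+R,\qquad Dh=-P^2w_1+(P^2)^*w_3 .
\end{equation}
Each term of $R$ and of $Dh$ contains two factors taken from $\Phi$, $w$ and
their first derivatives. Therefore, on $U_j^2$,
\begin{equation}\label{quad}
|h|_1\lesssim e^{-\varphi},\qquad |Dh|_0+|R|_1\lesssim e^{-2\varphi}.
\end{equation}

\subsubsection*{Decay of the error}

The next lemma replaces the boundary condition on the inner hypersurface.

\begin{lem}\label{lem-agmon}
On $U_j^4$ we have $|h|_1\lesssim e^{-\varphi-j^{2/3}\psi_j}$.
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff, depending only on $\psi_j/(t_jb)$, which is supported
in $U_j^2$ and equal to $1$ on $U_j^3$. Lemma \ref{lem-metric} gives
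$|d\chi|_g\leq C/t_j$. For a large fixed constant $m'$ and any $S>0$, put
\[
\gamma=\min(j^{2/3}\psi_j,S)-m'\psi,\qquad u=\chi e^\gamma h .
\]
By \eqref{quad} and $e^{-\psi}\leq\rho^{1/3}$, both $u$ and $Du$ have finite
norm. Since $d\psi$ is bounded for $g$, we may cut off by functions of
$\psi/t$ and let $t\to\infty$. So lemma \ref{lem-basic} applies to $u$. As
$|d\gamma|_g\leq C(j^{2/3}+m')$, it gives
\[
cN_j\|u\|^2\leq\|Du\|^2\leq C\|\chi e^\gamma Dh\|^2
+C\big\||d\chi|_ge^\gamma h\big\|^2+C(j^{2/3}+m')^2\|u\|^2 .
\]
The last term is absorbed on the left, because $j^{4/3}=o(N_j)$.

The other two terms are at most $Cj^C$, uniformly in $S$, if $m'$ is large.
For the first, use \eqref{quad} and $j^{2/3}\psi_j\leq\varphi$. For the
second, use \eqref{quad} and the fact that
$j^{2/3}\psi_j\leq j^{2/3}t_jb\leq\psi$ on the support of $d\chi$.

Letting $S\to\infty$, we obtain
$\|h\|_{L^2(B)}\lesssim e^{-\varphi-j^{2/3}\psi_j}$ for the balls contained
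in $U_j^3$. We conclude by \eqref{ell} and \eqref{quad}.
\end{proof}

By \eqref{h}, \eqref{quad} and lemma \ref{lem-agmon}, on $U_{j+1}$ we have
\[
|\Phi_{J_{j+1}}|_1\lesssim e^{-\varphi_j-j^{2/3}\psi_j},\qquad
|J_{j+1}-J_j|_2\lesssim e^{-\varphi_j}.
\]
In view of \eqref{gain} and \eqref{small}, this proves \eqref{ind} for $j+1$
when $j_0$ is large. The constants have been chosen in the order $m$, $m'$,
$j_0$, $\delta$.

\subsubsection*{Convergence}

Fix $k\geq1$, on which the constants may now depend, and put
$M_j=1+\sup_{U_j}|J_j|_{k+1}$. We use the standard inequalities for products,
compositions and elliptic equations, which are linear in the highest norms
\cite[II.2.2, II.3.3]{Ham82}. They give $|\Phi|_k\lesssim M_j$, and, after the
same rescaling as for \eqref{ell},
\[
|f|_{k+1}\lesssim|Qf|_k+M_j|f|_1 ,
\]
together with the same estimate for $k-1$. Hence
\begin{equation}\label{high}
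|w|_{k+1}+|J_{j+1}-J_j|_{k+1}\lesssim|\Phi_{J_j}|_k+M_je^{-\varphi_j}
\lesssim M_j .
\end{equation}
In each term of $Dh$ and $R$, one factor is estimated in a high norm by
$M_j$, and another in a low norm by $e^{-\varphi_j}$. So
$|Dh|_{k-1}+|R|_k\lesssim M_je^{-\varphi_j}$. Then
$|h|_k\lesssim M_je^{-\varphi_j}$, and therefore
\[
|\Phi_{J_{j+1}}|_k\lesssim M_je^{-\varphi_j}\quad\text{on }U_{j+1}.
\]
Insert this in \eqref{high} at the next step, and use \eqref{small}. For every
$p$ we obtain
\[
|J_{j+2}-J_{j+1}|_{k+1}\leq C_{k,p}\,j^{-2}\rho^p\,(M_j+M_{j+1})
\quad\text{on }U_{j+2}.
\]
The first increment $J_{j_0+1}-J_0$ is also $O(\rho^p)$ in this norm, by
\eqref{high} and the flatness of $\Phi_{J_0}$. Since the sets $U_j$ and the
balls $B(x)$ decrease with $j$, it follows that the sequence $M_j$ is
bounded.

Thus the $J_j$ converge with all their derivatives on
$U_\infty=\{\psi>2b\}$ to a structure $J$, which is integrable by
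\eqref{ind}. All derivatives of $J-J_0$ are $O(\rho^p)$ for every $p$. So $J$
extends smoothly to $X\cap\{a>0\}$, where it equals $J_0$. The union of this
set with $U_\infty$ is a neighbourhood of it in $\Omega$. This proves
theorems \ref{th-two} and \ref{th-zero}.\qed

\begin{rem}
The level sets of $\psi$ have only two positive Levi eigenvalues in case (I),
but $\psi$ itself has a third, in the normal direction. Lemma
\ref{lem-basic} uses this third eigenvalue, which a boundary condition on a
level set does not see.
\end{rem}

\section{The case of one positive eigenvalue}\label{sec-4}

\subsubsection*{Gluing}

\begin{lem}\label{lem-glue}
Suppose that both sides are fillable near $x\in X$. Then near $x$ there are
$n$ CR functions of class $C^1$ with independent differentials.
\end{lem}

\begin{proof}
Choose the two collars, $\rho\geq0$ and $\rho\leq0$, so that
$JT=\partial_\rho$ along $X$ on both. The two structures then agree along
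$X$. Together they define a Lipschitz almost complex structure whose
Nijenhuis tensor vanishes almost everywhere. Such a structure has holomorphic
coordinates of class $C^1$ \cite{HilTay03}, and we restrict these to $X$.
\end{proof}

\subsubsection*{Proof of theorem \ref{th-one}}

Near the origin of $\C\times\C^{n-2}\times\mathbb R$, with coordinates
$(z,s,u)$, put $w=u+iF(z,s)$. For the two parts of the theorem we take
respectively
\[
F=|z|^2-|s_1|^2-\dots-|s_r|^2,\qquad F=|z|^4(1+|s|^2).
\]
Let $\Delta_k\subset\C$ be the disc with centre $2^{-k}i$ and radius
$2^{-k-2}$. Let $\alpha=\sum\alpha_k$, where $\alpha_k\geq0$ is smooth,
nonzero and compactly supported in $\Delta_k$. Define $T^{0,1}X$ as the
common kernel of
\[
dw,\qquad ds_1,\ \dots,\ ds_{n-2},\qquad
\theta=dz+\alpha(w)z^{-1}d\overline w,
\]
and choose $\eta$ with $\eta(\partial_u)>0$.

Since $F(0,s)\leq0$, we have $z\neq0$ on the support of each $\alpha_k(w)$.
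If the $\alpha_k$ are small enough, $\theta$ is smooth and agrees with $dz$
to infinite order along $w=0$. The structure is involutive, because
$d(z\theta)$ is a multiple of $dw$.

In the first example, $X$ is the product of $\C^{n-2-r}$ with a CR manifold
of signature $(1,r)$. In the second, $F=|z^2|^2+|z^2s|^2$, so the unperturbed
Levi form is positive definite for $z\neq0$ and zero for $z=0$. This remains
true for the perturbed structure if each $\alpha_k$ is small enough.

We claim that $\partial_zf(0)=0$ for every CR function $f$ of class $C^1$
near $0$. On $Y=\{s=0\}$ write $df=\lambda\,dw+\beta\theta$, with $\lambda$
and $\beta$ continuous, so that $\beta(0)=\partial_zf(0)$. For $\im w>0$, the
fibre of $w$ in $Y$ is a circle $C_w$. Put $I(w)=\int_{C_w}f\,dz$. On $Y$,
\[
d(f\,dz\wedge dw)=\beta\alpha z^{-1}\,d\overline w\wedge dz\wedge dw .
\]
Hence $\partial I/\partial\overline w=\pm2\pi i\,\alpha\widehat\beta$, where
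$\widehat\beta(w)$ is the mean of $\beta$ on $C_w$.

So $I$ is holomorphic on the complement of the $\overline\Delta_k$ in a small
upper half-disc. This set is connected, and $I$ tends to $0$ on the real
axis, so $I$ vanishes on it. Stokes' formula gives
$\int\alpha_k\widehat\beta=0$ for large $k$. Dividing by $\int\alpha_k$ and
letting $k\to\infty$, we get $\beta(0)=0$, as claimed.

By lemma \ref{lem-glue}, the two sides cannot both be fillable near $0$. In
the second example, and in the first when $r\neq1$, the other side is
fillable by theorem \ref{th-two} or theorem \ref{th-zero}. So the given side
is not.

If $r=1$, we also replace $ds_1$ by
$ds_1-\alpha(-w)s_1^{-1}d\overline w$. For the same reasons as before, the
structure is smooth and involutive. The new form pulls back to zero on $Y$,
where $\im w\geq0$, so the claim still holds. The involution
$(z,s_1,u)\mapsto(s_1,z,-u)$, which fixes the other coordinates, now
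preserves the CR structure and exchanges the two sides. If one side were
fillable near $0$, both would be. Hence neither is.\qed

\medskip
The corollary follows. If the signature is not $(1,1)$, then on at least one
side the number of positive eigenvalues is $0$ or at least $2$. In the former
case $\ker\cL=0$, so theorem \ref{th-zero} applies with $q=0$. The exception
is the example with $n=3$ and $r=1$.

\end{document}
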